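\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathpazo,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem}}{\hfill$\triangle$\end{rem}}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newenvironment{definition}{\begin{defin}}{\hfill$\oslash$\end{defin}}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Zcal}{\mathcal Z}
\newcommand{\gfrak}{\mathfrak g}
\newcommand{\nfrak}{\mathfrak n}
\newcommand{\pfrak}{\mathfrak p}
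\newcommand{\Sfrak}{\mathfrak S}
\newcommand{\nsf}{\mathsf n}
\newcommand{\ubf}{\mathbf u}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ht}{\widetilde H}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}

\title[Root stacks and Dedekind zeta functions]{Hall algebras of root stacks and central values of Dedekind zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a counting identity in the Hall algebra of vector bundles with a nilpotent endomorphism on a root stack over a curve. We then extend it from curves to number fields, and from parabolic structures to arbitrary level. The result is a summation formula for the Dedekind zeta functions of the extensions of degree $r$ of a number field $F$. Up to a rapidly decreasing error, a smooth average of these functions is a sum, over the partitions of $r$, of hook products of values of $\zeta_F$. The factors at stacky points are modified Macdonald polynomials. As a consequence, for every $r\geq 2$ and all large $D$, at least $D^{1/4-\varepsilon}$ number fields $K$ of degree $r$, with Galois group $\Sfrak_r$ and discriminant at most $D$, satisfy $\zeta_K(1/2)<0$. We prove a non-vanishing theorem of this kind over every number field, at every point of the critical strip, and with finitely many local conditions prescribed at will.
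\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to transport a computation in the Hall algebra of a root stack over a curve to number fields, and to deduce from it a non-vanishing theorem for Dedekind zeta functions in every degree.

The arithmetic statement needs no preparation, so we give it first. The second half of the introduction explains where it comes from.

\subsection{Values of Dedekind zeta functions}

The Dedekind zeta function of a number field may vanish at $s=1/2$ \cite{Arm}. This is not expected to happen for an \emph{$\Sfrak_r$-field}, that is, a field of degree $r$ whose Galois closure has group $\Sfrak_r$. Non-vanishing for infinitely many fields is known in the quadratic case \cite{Jut,GH,Sou} and for cyclic cubic fields \cite{BY}. Shankar, S\"odergren and Templier \cite{SST} proved that infinitely many $\Sfrak_3$-fields have a negative central value. Their proof rests on the parametrization of cubic rings by binary cubic forms, and no such parametrization is available beyond degree five. We know of no earlier proof that in every degree there is even one field with $\zeta_K(1/2)\neq0$.

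Let $F$ be a number field and $r\geq2$. Fix a finite set of places of $F$ and, at each of these places $v$, an \'etale $F_v$-algebra $K_v$ of degree $r$. Let $\mathcal F(D)$ be the set of isomorphism classes of $\Sfrak_r$-extensions $K/F$ of degree $r$ with $|\disc K|\leq D$ and $K\otimes_FF_v\simeq K_v$ at the given places.

\begin{theorem}\label{thm:main}
Let $0<\re s_0<1$, put $\sigma\coloneqq\max(\re s_0,1-\re s_0)$, and let $\varepsilon>0$. The following hold for all sufficiently large $D$.
\begin{itemize}
\item At least $D^{\sigma/2-\varepsilon}$ fields $K\in\mathcal F(D)$ satisfy $\ord_{s_0}\zeta_K\leq\ord_{s_0}\zeta_F$.
\item If $s_0$ is real and $\zeta_F(s_0)\neq0$, at least $D^{\sigma/2-\varepsilon}$ fields $K\in\mathcal F(D)$ satisfy $\zeta_K(s_0)/\zeta_F(s_0)>0$.
\end{itemize}
\end{theorem}

In particular, a common zero of these $\zeta_K$ in the critical strip is a zero of $\zeta_F$. Since $\zeta_\Q(1/2)<0$, we also obtain the following.

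\begin{corollary}\label{cor:main}
For every $r\geq2$, every signature and all large $D$, at least $D^{1/4-\varepsilon}$ of the $\Sfrak_r$-fields $K$ of that signature with $|\disc K|\leq D$ satisfy $\zeta_K(1/2)<0$.
\end{corollary}

\subsection{Zeta functions and Hall algebras}

\subsubsection*{Hall algebras and root stacks}

Kapranov \cite{Kap} identified the Hall algebra of vector bundles on a curve $X$ over $\F_q$ with the algebra of unramified automorphic forms for all the groups $\GL_r$. Replacing $X$ by a root stack $\Xcal$ allows parahoric level at the stacky points. The resulting Hall algebras were studied by Lin \cite{Lin} and by Sala and Schiffmann \cite{SS}, who describe their spherical parts in terms of $\zeta_X$.

The best known application of this circle of ideas is the count of bundles with a nilpotent endomorphism, and hence of indecomposable bundles. It is due to Schiffmann \cite{Sch} for $X$ and to Mellit \cite{Mel} for $\Xcal$. Chaudouard and Laumon \cite{ChL} had related this count to the nilpotent part of the trace formula.

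We add a global section to the data being counted. Let $\Xcal$ have $k$ stacky points, and consider
\[
R_\Xcal\coloneqq\sum_{(E,\Phi)}\frac{|H^0(E)|\,\wt(E)}{|\Aut(E,\Phi)|}\ \Big/\ \sum_{(E,\Phi)}\frac{\wt(E)}{|\Aut(E,\Phi)|}\ .
\]
Here $E$ is a vector bundle on $\Xcal$ and $\Phi$ is a nilpotent endomorphism. The monomial $\wt(E)$ records the rank in a variable $T$, the Euler characteristic in $z$, and the type at the $i$-th stacky point in a set of variables $\ubf_i$. Both sums have to be truncated, but their ratio has a limit (Section~\ref{sec:hall}). We write $a,l,h$ for the arm, leg and hook length of a cell $\square$ of a partition, and $\Ht_\lambda$ for the modified Macdonald polynomial.

\begin{theorem}\label{thm:curve}
We have
\[
R_\Xcal=\sum_\lambda T^{|\lambda|}\prod_{\square\in\lambda}z^{(1-g_X)(2l+1)}\zeta_X(q^az^h)\ \prod_{i=1}^k\Ht_\lambda(\ubf_i;qz,z^{-1})\ .
\]
\end{theorem}

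Up to a change of variables, the right-hand side is the series of Hausel, Letellier and Rodriguez-Villegas \cite{HLRV} with the Weil numbers of $X$ inserted. The results of \cite{Sch,Mel} concern the residue of its plethystic logarithm at $z=1$. A relation between this series and sheaves with a section was predicted, for stable pairs on orbifold threefolds, in \cite{CDDP}.

\subsubsection*{Number fields}

Kapranov, Schiffmann and Vasserot \cite{KSV} defined a Hall algebra for $\operatorname{Spec}\Z$. Mellit asked in \cite{Mel} whether the counting formulas have a parallel over number fields, and what replaces the Macdonald polynomials at the infinite places. Our second main result provides such a parallel, at arbitrary level.

Let $\A$ be the ring of adeles of $F$. Let $f=\otimes f_v$ and $\varphi=\otimes\varphi_v$ be Schwartz--Bruhat functions on $\mathfrak{gl}_r(\A)$ and $\A^r$. For a monic irreducible $P\in F[x]$ of degree $r$, with companion matrix $C_P$, put
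\begin{equation}\label{eq:OP}
O_P(f,\varphi,s)\coloneqq\int_{\GL_r(\A)}f(g^{-1}C_Pg)\,\varphi(g^{-1}e_1)\,|\det g|^{-s}\,dg\ .
\end{equation}
This is the zeta function of the field $F[x]/(P)$, corrected at finitely many places. We call $f$ \emph{elliptic} if, for some finite place $v_0$, it is supported on matrices whose component at $v_0$ has irreducible characteristic polynomial. We view a real number $t>0$ as the idele equal to $t$ at all infinite places and to $1$ elsewhere, so that $|t|=t^{[F:\Q]}$, and we put $f_t(Y)\coloneqq f(t^{-1}Y)$.

\begin{theorem}\label{thm:sum}
Let $r\geq2$, let $f$ be elliptic, and let $S$ be a sufficiently large finite set of places. For every $R>0$ we have, as $t\to\infty$,
\begin{multline*}
\sum_PO_P(f_t,\varphi,s)\\
=\sum_{|\lambda|=r}|t|^{\frac{r(r+1)}2+s\,\nsf(\lambda)+(1-s)\,\nsf(\lambda')}\prod_{v\in S}Z_{\lambda,v}(\hat f_v,\varphi_v,s)\prod_{\square\in\lambda}\zeta_F^S(hs-a)+O(t^{-R})\ ,
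\end{multline*}
uniformly for $s$ in compact subsets of $\C\setminus\{0,1\}$. The error term is zero for large $t$ if $\hat f$ has compact support.
\end{theorem}

The local integrals $Z_{\lambda,v}$ are defined by \eqref{eq:Zlambda} and are meromorphic in $s$. The terms of the sum over $\lambda$ may have poles, which cancel outside $\{0,1\}$. At a place of parahoric level and large residue characteristic, $Z_{\lambda,v}$ is given by $\Ht_\lambda$ (Proposition~\ref{prop:local}). We do not evaluate it in closed form at the infinite places.

Both identities come from one recursion. The section generates a subobject. Serre duality turns the count of extensions by this subobject into a sum over morphisms from it to the quotient. Each such morphism generates a new subobject, and so on. Over a number field, Poisson summation takes the place of Serre duality. The local factors produced by the recursion are evaluated on root stacks over $\PP^1$, following the strategy of \cite{Mel}.

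\subsubsection*{Relation to the trace formula}

Integrating the kernel of the trace formula against an Eisenstein series is an idea of Zagier \cite{Zag} and of Jacquet and Zagier \cite{JZ}. For $r=2$, the two terms of Theorem~\ref{thm:sum} are the Lie algebra analogues of their unipotent terms. The method was developed for $\GL_r$ by Flicker \cite{Fli} and Yang \cite{Yang}, with the holomorphy of adjoint $L$-functions in view. What is new here is the evaluation of the whole nilpotent contribution, in any rank, as a finite sum of Euler products. The link between orbital integrals and zeta functions of orders was studied by Yun \cite{Yun}. The use of positive local corrections to pass from orders to fields appears in \cite{SST}.

\begin{remark}
For $r=2,3$, the results of \cite{Sou,SST} give many more fields with non-zero central value than Corollary~\ref{cor:main}. We do not obtain a positive proportion of fields. The inequality in Theorem~\ref{thm:main} is an equality whenever $\zeta_K/\zeta_F$ is entire, which we do not prove.
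\end{remark}

\subsection*{Contents of the paper}

Section~\ref{sec:hall} establishes the recursion on a root stack and writes $R_\Xcal$ as a sum of Euler products. In Section~\ref{sec:line} we compute the local factors and prove Theorem~\ref{thm:curve}. Section~\ref{sec:number} treats number fields and proves Theorem~\ref{thm:sum}. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:values}.

\subsection*{Notations and conventions}

The cells of a partition $\lambda$ are the pairs $(i,j)$ with $j\geq0$ and $0\leq i<\lambda_{j+1}$. The arm of such a cell is $a=\lambda_{j+1}-i-1$, its leg is $l=\lambda'_{i+1}-j-1$, and $h=a+l+1$. Summing over cells, we have $\nsf(\lambda)\coloneqq\sum j=\sum l$ and $\nsf(\lambda')=\sum i$.

Over any field, $V_\lambda$ is the quotient of the polynomial ring in $x,y$ by the monomial ideal whose complement is $\{x^iy^j\mid (i,j)\in\lambda\}$. It is graded by the degree in $y$, and $x_\lambda,y_\lambda\in\End(V_\lambda)$ are the two multiplication operators. We write $\Exp$ for the plethystic exponential. In it $q$ is treated as a variable and specialized afterwards. Finally, $\rho\coloneqq r(r-1)/2$.

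\section{Hall algebra of nilpotent pairs on a root stack over a curve}\label{sec:hall}

\subsection{Preliminaries}

Let $X$ be a smooth, projective, geometrically connected curve of genus $g_X$ over $\F_q$. Let $\pi\colon\Xcal\to X$ be the root stack of orders $n_1,\dots,n_k\geq1$ at distinct rational points $p_1,\dots,p_k$, with stacky points $\pfrak_1,\dots,\pfrak_k$. We use the following facts; see \cite{BV} and \cite[Sections~2 and~3]{SS}. A vector bundle $E$ on $\Xcal$ amounts to the bundle $\pi_*E$ together with flags
\[
0=E_{i,0}\subseteq\cdots\subseteq E_{i,n_i}=(\pi_*E)|_{p_i}\ .
\]
The functor $\pi_*$ is exact. Serre duality holds with $\omega\coloneqq\pi^*\omega_X\otimes\Ocal_\Xcal(\sum_i(n_i-1)\pfrak_i)$. We put $\ubf_i=(u_{i,1},\dots,u_{i,n_i})$ and
\[
\wt(E)\coloneqq T^{\rk E}z^{\chi(\pi_*E)}\prod_{i,j}u_{i,j}^{\dim E_{i,j}/E_{i,j-1}}\ .
\]
This weight is multiplicative in short exact sequences.

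\begin{definition}
A \emph{pair} is a vector bundle on $\Xcal$ with a nilpotent endomorphism $\Phi$. A pair $E$ is \emph{$c$-bounded} if $\pi_*E$ has no non-zero map to a line bundle of degree less than $-c$.
\end{definition}

Pairs form an exact category, whose morphisms, extensions and automorphisms we mark with an index $\Phi$. Extensions of $c$-bounded pairs are $c$-bounded. So is the target of a generically surjective morphism from a $c$-bounded pair. If $E$ is $c$-bounded, then $E\otimes\omega^{-1}$ is $(c+c_0)$-bounded, where $c_0\coloneqq2g_X+k$.

By Riemann--Roch, the Harder--Narasimhan slopes of $\pi_*E$ are bounded below when $E$ is $c$-bounded. Hence, for any pair $P$, the series
\[
S_c(P)\coloneqq\sum_{E\ c\text{-bounded}}\frac{|\Hom_\Phi(P,E)|\,\wt(E)}{|\Aut_\Phi E|}
\]
is a well-defined element of $\Q[u_{i,j}]((z))[[T]]$ with constant term $1$.

\subsection{The recursion}

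We use the untwisted Hall product
\[
(f_1*f_2)(E)\coloneqq\sum_Af_1(E/A)f_2(A)\ ,
\]
where $A$ runs over the subpairs of $E$ with locally free quotient. We put $\int f\coloneqq\sum_Ef(E)\wt(E)/|\Aut_\Phi E|$.

\begin{lemma}\label{lem:ext}
For any pairs $A$ and $B$, we have $\int1_B*1_A=|\Hom_\Phi(A,B\otimes\omega)|\int1_B\int1_A$.
\end{lemma}

\begin{proof}
By Riedtmann's formula, the identity holds with the factor $|\Ext^1_\Phi(B,A)|/|\Hom_\Phi(B,A)|$. Let $\delta_i$ be the endomorphism $e\mapsto\Phi_Ae-e\Phi_B$ of $\Ext^i(B,A)$. Then $\Hom_\Phi(B,A)=\ker\delta_0$, and there is an exact sequence
\[
0\to\coker\delta_0\to\Ext^1_\Phi(B,A)\to\ker\delta_1\to0\ .
\]
Since $|\ker\delta_i|=|\coker\delta_i|$, the factor equals $|\coker\delta_1|$. By Serre duality, $\coker\delta_1$ is dual to $\Hom_\Phi(A,B\otimes\omega)$.
\end{proof}

Fix $r_0$ and work modulo $T^{r_0+1}$. Let $P_0\coloneqq\Ocal_\Xcal[x]/(x^{r_0})$, with $\Phi=x$. Then $\Hom_\Phi(P_0,E)=H^0(E)$ for $\rk E\leq r_0$. A \emph{chain} is a sequence of non-zero pairs $A_1,\dots,A_\ell$, with $\ell\geq0$, together with generically surjective morphisms of pairs $P_0\to A_1$ and $A_j\to A_{j+1}\otimes\omega$.

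\begin{proposition}\label{prop:recursion}
For $c\geq r_0c_0$, the ratio $S_c(P_0)/S_c(0)$ equals, modulo $T^{r_0+1}$, the sum of $\prod_j\wt(A_j)$ over the isomorphism classes of chains.
\end{proposition}

\begin{proof}
Let $e_P(A)$ be the number of generically surjective morphisms of pairs $P\to A$. Sorting morphisms by the saturation of their image gives $|\Hom_\Phi(P,-)|=1*e_P$. This is the identity used for framed quiver representations in \cite{ER}.

Suppose that $P$ is $c$-bounded and that $A\subseteq E$ has $e_P(A)\neq0$. Then $A$ is $c$-bounded, so $E$ is $c$-bounded if and only if $E/A$ is. Lemma~\ref{lem:ext} therefore gives
\[
S_c(P)=S_c(0)+\sum_{A\neq0}\frac{e_P(A)\,\wt(A)}{|\Aut_\Phi A|}\,S_c(A\otimes\omega^{-1})\ .
\]
The group $\Aut_\Phi A$ acts freely on generically surjective morphisms. Start from the $0$-bounded pair $P_0$ and apply this formula repeatedly. Each step raises the degree in $T$, and raises the bound by at most $c_0$. The assertion follows.
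\end{proof}

The series $R_\Xcal$ of the introduction is, by definition, the limit of these ratios.

\subsection{Factorization}

Let $L$ be a non-archimedean local field with ring of integers $\Ocal$ and uniformizer $\varpi$. An \emph{$n$-lattice} in an $L$-vector space is an increasing sequence of lattices $\Lambda=(\Lambda_i)_{i\in\Z}$ with $\Lambda_{i-n}=\varpi\Lambda_i$. This is a vector bundle on the $n$-th root stack of $\operatorname{Spec}\Ocal$. Its \emph{type} is $\mu=(\dim\Lambda_i/\Lambda_{i-1})_{1\leq i\leq n}$.

\begin{definition}
An $n$-lattice $\Lambda$ in $V_\lambda$ is \emph{admissible} if every $\Lambda_i$ is graded and
\[
1\in\Lambda_0\ ,\qquad x_\lambda\Lambda_i\subseteq\Lambda_i\ ,\qquad y_\lambda\Lambda_i\subseteq\Lambda_{i+n-1}\ .
\]
Let $\ind\Lambda\in\Z$ be the length of $\Lambda_0$ relative to the lattice spanned by the monomials, counted positively for larger lattices. Summing over admissible $n$-lattices, we set
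\[
\Zcal_{\lambda,n}(L;\ubf,z)\coloneqq\sum_\Lambda z^{\ind\Lambda}\,\ubf^{\mathrm{type}(\Lambda)}\ ,\qquad\Zcal_\lambda(L;z)\coloneqq\Zcal_{\lambda,1}(L;1,z)\ .
\]
\end{definition}

For admissible $\Lambda$ we have $x^iy^j\in\Lambda_{j(n-1)}$. Hence $\Zcal_{\lambda,n}\in\Z[\ubf]((z))$ and $\Zcal_\lambda\in1+z\Z[[z]]$. For $L=\F_q((\varpi))$, put $C_{\lambda,n}(\ubf)\coloneqq\Zcal_{\lambda,n}/\Zcal_\lambda$. Let $L_p$ be the completion of $\F_q(X)$ at a closed point $p$, and put
\[
\Omega_\lambda(X)\coloneqq z^{(1-g_X)(|\lambda|+2\nsf(\lambda))}\prod_{p\in X}\Zcal_\lambda(L_p;z^{\deg p})\ .
\]

\begin{proposition}\label{prop:factor}
We have $R_\Xcal=\sum_\lambda T^{|\lambda|}\,\Omega_\lambda(X)\prod_{i=1}^kC_{\lambda,n_i}(\ubf_i)$.
\end{proposition}

\begin{proof}
A chain gives a graded bundle $A=\bigoplus A_j$ with an endomorphism $\Phi$ of degree zero, a commuting map $\theta\colon A\to A\otimes\omega$ of degree one, and a section of $A_1$. Fix a non-zero rational differential $\nu$ on $X$. The generic fibre of $A$ is generated by the section under $\Phi$ and $\theta/\nu$, and $\Phi$ is nilpotent. So it is isomorphic to $(V_\lambda,x_\lambda,y_\lambda,1)$ by a unique isomorphism, where $\lambda_j=\rk A_j$.

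A chain of shape $\lambda$ is thus a family of local lattices in $V_\lambda$, almost all equal to the monomial lattice. At a point $p$ with $\ord_p\nu=m$, the conditions on the lattice are those of admissibility with $\varpi^my_\lambda$ in place of $y_\lambda$. Multiplying the part of degree $j$ by $\varpi^{-mj}$ makes the lattice admissible. This preserves the type and raises the index by $m\,\nsf(\lambda)$. Since $\deg\nu=2g_X-2$, the resulting admissible lattices $\Lambda_p$ satisfy
\[
\chi(\pi_*A)=(1-g_X)(|\lambda|+2\nsf(\lambda))+\sum_p\deg(p)\ind\Lambda_p\ .
\]
Now apply Proposition~\ref{prop:recursion}.
\end{proof}

\section{Root stacks over the projective line and Macdonald polynomials}\label{sec:line}

\subsection{Preliminaries on Macdonald polynomials}

Our references are \cite{GHT} and \cite[Chapter~VI]{Mac}. Let $\Ht_\lambda(\ubf)=\Ht_\lambda(\ubf;\alpha,\beta)$, and put
\[
\kappa\coloneqq(\alpha-1)(1-\beta)\ ,\quad w_\lambda\coloneqq\prod_{\square\in\lambda}(\alpha^a-\beta^{l+1})(\alpha^{a+1}-\beta^l)\ ,\quad B_\lambda\coloneqq\sum_{(i,j)\in\lambda}\alpha^i\beta^j\ .
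\]
In one variable, $\Ht_\lambda(u)=u^{|\lambda|}$. With $e_r$ the elementary symmetric functions, the Cauchy identity reads
\begin{equation}\label{eq:cauchy}
\Pi\coloneqq\Exp\big(Te_1(\ubf)e_1(\ubf')/\kappa\big)=\sum_\lambda T^{|\lambda|}\,\Ht_\lambda(\ubf)\Ht_\lambda(\ubf')/w_\lambda\ .
\end{equation}
Macdonald's operator sends a symmetric function $H$ to the constant term in $\tau$ of $H[\ubf-\kappa/\tau]\Exp[-\tau\ubf]$. It acts on $\Ht_\lambda$ by $1+\kappa B_\lambda$, and it sends $\Pi$ to $\Pi\sum_{r\geq0}T^re_r(\ubf)e_r(\ubf')$. Therefore
\begin{equation}\label{eq:operator}
\frac\Pi\kappa\sum_{r\geq1}T^re_r(\ubf)e_r(\ubf')=\sum_\lambda T^{|\lambda|}B_\lambda\,\Ht_\lambda(\ubf)\Ht_\lambda(\ubf')/w_\lambda\ .
\end{equation}

From now on $\alpha=qz$ and $\beta=z^{-1}$. Then
\begin{equation}\label{eq:norm}
\frac1\kappa=\sum_{m\geq1}\frac{q^m-1}{q-1}z^m\ ,\qquad\frac1{w_\lambda}=z^{|\lambda|+2\nsf(\lambda)}\prod_{\square\in\lambda}\zeta_{\PP^1}(q^az^h)\ .
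\end{equation}
The $B_\lambda=\sum q^iz^{i-j}$ remain distinct, because the coefficients of $B_\lambda$ determine the lengths of the diagonals of $\lambda$. The Kostka--Macdonald coefficients $K_{\nu\lambda}$ are polynomials with $K_{\nu\lambda}(0,0)=\delta_{\nu\lambda}$. Hence
\begin{equation}\label{eq:leading}
\Ht_\lambda=z^{-\nsf(\lambda)}\sum_\nu K_{\nu\lambda}(qz,z)\,s_\nu=z^{-\nsf(\lambda)}\big(s_\lambda+O(z)\big)\ .
\end{equation}

\subsection{Two and three stacky points}

\begin{lemma}\label{lem:line}
Let $X=\PP^1$.
\begin{enumerate}
\item If $\Xcal$ has orders $n,n'$ at $0,\infty$, with variables $\ubf,\ubf'$, then $R_\Xcal=\Pi$.
\item If $\Xcal$ has orders $n,n,2$ at $0,\infty,1$, with variables $\ubf,\ubf',(\tau,1)$, then the coefficient of $\tau$ in $R_\Xcal$ is the left-hand side of \eqref{eq:operator}.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the argument of \cite{Hua,Sch}. Let $E=\bigoplus E_i^{\oplus m_i}$, where the $E_i$ are pairwise non-isomorphic and $\End(E_i)=\F_q$. The number of nilpotent endomorphisms of $E$, divided by $|\Aut E|$, is $\prod_iq^{m_i^2-m_i}/|\GL_{m_i}(\F_q)|$. Moreover,
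\[
\sum_{m\geq0}\frac{q^{m^2-m}}{|\GL_m(\F_q)|}\,w^m=\Exp\Big(\frac w{q-1}\Big)\ .
\]
So each such $E_i$ contributes to $R_\Xcal$ the factor $\Exp\big(\wt(E_i)(q^{h^0(E_i)}-1)/(q-1)\big)$.

(1) With two stacky points, every vector bundle is a sum of line bundles, by the Birkhoff decomposition (cf.\ \cite{GL}). There is exactly one line bundle of each weight $Tz^mu_iu'_j$, and it has $h^0=\max(m,0)$. We conclude by \eqref{eq:norm}.

(2) Modulo $\tau^2$, the only further indecomposables are bundles $L_1\oplus\dots\oplus L_r$ as in (1), equipped with a line in the fibre at $1$. All coordinates of a generator of this line must be non-zero.

Write line bundles as $\Ocal(b\,\pfrak_0+b'\,\pfrak_\infty)$, with $(b,b')\in\Z^2/\Z(n,-n)$. There is a non-zero map $L_i\to L_j$ if and only if, for suitable representatives, both coordinates of $L_i$ are at most those of $L_j$. In that case there is a map which does not vanish at $1$. If $i\neq j$, it gives an automorphism which kills a coordinate of the line. So an indecomposable has $\Hom(L_i,L_j)=0$ for all $i\neq j$. Conversely, every such set of line bundles carries a unique indecomposable, and its endomorphism ring is $\F_q$.

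The preimage in $\Z^2$ of such a set is the graph of a decreasing bijection $I\to J$. Here $I,J\subseteq\Z$ are unions of $r$ residue classes modulo $n$. For fixed $I$ and $J$, the decreasing bijections form a $\Z$-torsor, and a shift by one changes $\chi$ by one. So there is exactly one indecomposable of weight $\tau T^rz^m\,\mathbf m$ for each $m\in\Z$ and each monomial $\mathbf m$ of $e_r(\ubf)e_r(\ubf')$.

Finally, $\deg\pi_*L_j\geq\deg\pi_*L_i+2$ would give a non-zero map $L_i\to L_j$. Hence these degrees differ by at most one, and $h^0=\max(m,0)$. We conclude again by \eqref{eq:norm}.
\end{proof}

\subsection{The local factors}

\begin{theorem}\label{thm:lattices}
For every prime power $q$, every partition $\lambda$ and every $n\geq1$,
\[
\Zcal_{\lambda,n}\big(\F_q((\varpi));\ubf,z\big)=\Ht_\lambda(\ubf;qz,z^{-1})\prod_{\square\in\lambda}\frac1{1-q^az^h}\ .
\]
\end{theorem}

\begin{proof}
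Fix $r$ and $n\geq r$, let $\lambda$ run over the partitions of $r$, and write $\Omega_\lambda=\Omega_\lambda(\PP^1)$. Let $b_\lambda$ be the coefficient of $\tau$ in $C_{\lambda,2}(\tau,1)$. By Proposition~\ref{prop:factor} and Lemma~\ref{lem:line}, we have over $\Q((z))$, for all $n'$,
\begin{align}
\sum_\lambda\Omega_\lambda\,C_{\lambda,n}(\ubf)C_{\lambda,n'}(\ubf')&=\sum_\lambda\Ht_\lambda(\ubf)\Ht_\lambda(\ubf')/w_\lambda\ ,\label{eq:two}\\
\sum_\lambda b_\lambda\Omega_\lambda\,C_{\lambda,n}(\ubf)C_{\lambda,n}(\ubf')&=\sum_\lambda B_\lambda\Ht_\lambda(\ubf)\Ht_\lambda(\ubf')/w_\lambda\ .\label{eq:three}
\end{align}
By \eqref{eq:leading}, the $\Ht_\lambda(\ubf)$ form a basis of the space of symmetric polynomials of degree $r$. Comparing ranks in \eqref{eq:two} for $n'=n$, we see that the $C_{\lambda,n}$ form a basis of the same space.

View the two tensors as linear maps from the dual of this space to the space. Compose the second with the inverse of the first. The resulting operator has the $C_{\lambda,n}$ as eigenvectors. It also has the $\Ht_\lambda$ as eigenvectors, with distinct eigenvalues $B_\lambda$. So there are scalars $c_\lambda$ and a permutation $\lambda\mapsto\lambda^*$ with
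\[
C_{\lambda,n}=c_\lambda\Ht_{\lambda^*}\ ,\qquad\Omega_\lambda c_\lambda^2=1/w_{\lambda^*}\ .
\]
Now \eqref{eq:two} gives $C_{\lambda,n'}=c_\lambda\Ht_{\lambda^*}$ for every $n'$. Since $C_{\lambda,1}(u)=u^r$, we get $c_\lambda=1$. Comparing orders in $z$ in $\Omega_\lambda=1/w_{\lambda^*}$ gives $\nsf(\lambda^*)=\nsf(\lambda)$. By \eqref{eq:leading}, the lowest term of $\Zcal_{\lambda,n}$ is then $z^{-\nsf(\lambda)}s_{\lambda^*}$.

Consider the $n$-lattice for which $\Lambda_m$ is spanned by the vectors $\varpi^{-\lfloor(m-j(n-1))/n\rfloor}x^iy^j$. It is admissible, its index is $-\nsf(\lambda)$, and its type is a permutation of $\lambda$. Hence the monomial $\ubf^\lambda$ occurs in $s_{\lambda^*}$, and $\lambda\leq\lambda^*$ in the dominance order. This holds for all $\lambda$, so $\lambda^*=\lambda$.

It remains to compute $\Zcal_\lambda$. Put $G_q(z)\coloneqq\Zcal_\lambda(\F_q((\varpi));z)\prod_\square(1-q^az^h)$. By \eqref{eq:norm}, the identity $\Omega_\lambda=1/w_\lambda$ says that
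\[
\prod_{p\in\PP^1}G_{q^{\deg p}}(z^{\deg p})=1
\]
for every $q$. Suppose that $G_q\equiv1\bmod z^m$ for all $q$, which is true for $m=1$. The coefficient of $z^m$ in the product is then $q+1$ times its coefficient in $G_q$, so the latter vanishes. By induction, $G_q=1$.
\end{proof}

Theorem~\ref{thm:curve} follows from Proposition~\ref{prop:factor} and Theorem~\ref{thm:lattices}.

\section{The summation formula over a number field}\label{sec:number}

\subsection{Preliminaries}

Let $F$ be a number field and $r\geq2$. Put $V=F^r$, $G=\GL(V)$ and $\gfrak=\End(V)$. Fix a non-trivial character $\psi$ of $\A/F$. Vector spaces carry the self-dual measures, and unipotent groups carry the measure of their Lie algebras, through $U\mapsto1+U$. We normalize $dg$ by $\vol G(\Ocal_v)=1$ at finite places, and write $\mathbf K\subset G(\A)$ for the standard maximal compact subgroup. The Fourier transform on $\gfrak(\A)$ is
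\[
\hat f(Y)\coloneqq\int f(Y')\,\psi(-\tr YY')\,dY'\ .
\]
At a finite place, the \emph{standard} functions are the characteristic functions of $\gfrak(\Ocal_v)$ and $\Ocal_v^r$.

An element of $G(F)\backslash G(\A)$ is an arithmetic vector bundle with level structure. Its number of endomorphisms is replaced by
\[
\Theta_f(g)\coloneqq\sum_{Y\in\gfrak(F)}f(g^{-1}Yg)\ .
\]
Poisson summation gives $\Theta_f=\Theta_{\hat f}$. Its non-zero sections are counted by the mirabolic Eisenstein series
\[
\Eis(g,\varphi,s)\coloneqq\int_{F^\times\backslash\A^\times}\ \sum_{0\neq\xi\in V}\varphi\big((cg)^{-1}\xi\big)\,|\det cg|^{-s}\,d^\times c\ ,
\]
which is a function on $[G]\coloneqq\A^\times G(F)\backslash G(\A)$.

We recall the following from \cite[Section~4]{JS}. The integral converges absolutely for $\re s>1$ and continues meromorphically, with at most simple poles at $s=0,1$ and no others. It satisfies $\Eis(g,\varphi,s)=\Eis({}^tg^{-1},\hat\varphi,1-s)$. It has moderate growth in $g$, uniformly for $s$ in a vertical strip and away from the poles.

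\subsection{The elliptic side}

\begin{lemma}\label{lem:decay}
Let $f=f_\infty\otimes f_{\mathrm{fin}}$ be elliptic, with $f_{\mathrm{fin}}$ fixed. Then $\Theta_{|f|}$ is rapidly decreasing on $[G]$. The implied constants are bounded by Schwartz seminorms of $f_\infty$.
\end{lemma}

\begin{proof}
By reduction theory we may take $g=\mathbf a\,g_0$. Here $g_0$ lies in a fixed compact set and $\mathbf a=\operatorname{diag}(a_1,\dots,a_r)$, with real $a_1\geq\dots\geq a_r>0$. Put $H=\max_ka_k/a_{k+1}$. The matrices $Y$ which contribute lie in a fixed lattice and have no invariant subspace other than $0$ and $V$. So for each $k$ there is a non-zero entry $Y_{ij}$ with $i>k\geq j$. This gives $\|\mathbf a^{-1}Y\mathbf a\|\gg H$. We also have $\|\mathbf a^{-1}Y\mathbf a\|\gg H^{1-r}\|Y\|$. Hence $\|\mathbf a^{-1}Y\mathbf a\|^{r+1}\gg H\|Y\|$. For every $R$, the sum $\Theta_{|f|}(g)$ is therefore at most a seminorm of $f_\infty$ times $\sum_{Y\neq0}(H\|Y\|)^{-R}$.
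\end{proof}

For elliptic $f$ we may thus define
\[
I(f,\varphi,s)\coloneqq\int_{[G]}\Theta_f(g)\Eis(g,\varphi,s)\,dg\ .
\]
It is holomorphic for $s\neq0,1$, and it is a tempered distribution in $f_\infty$, locally uniformly in $s$.

Split $\Theta_f=\sum_P\Theta_{f,P}$ according to the characteristic polynomial $P$ of $Y$, which is irreducible. The pairs $(Y,\xi)$ with given $P$ and $\xi\neq0$ form one free $G(F)$-orbit, that of $(C_P,e_1)$. So the integral of $\Theta_{f,P}\Eis$ unfolds to \eqref{eq:OP} for $\re s>1$, and it provides the continuation of $O_P$. We obtain
\begin{equation}\label{eq:elliptic}
I(f,\varphi,s)=\sum_PO_P(f,\varphi,s)\ ,\qquad O_P(f,\varphi,s)=O_P(f^\top,\hat\varphi,1-s)\ ,
\end{equation}
where $f^\top(Y)=f({}^tY)$. The sum converges absolutely and locally uniformly for $s\neq0,1$.

For factorizable data and $\re s>1$, we have $O_P=\prod_vO_{P,v}$, with local integrals of the same form. Put
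\[
\Delta(Y,\xi)\coloneqq\det(\xi,Y\xi,\dots,Y^{r-1}\xi)\ .
\]
Let $P$ vary over all monic polynomials of degree $r$. The map $(g,P)\mapsto(g^{-1}C_Pg,g^{-1}e_1)$ is an isomorphism onto $\{\Delta\neq0\}\subset\gfrak\times V$, under which $\Delta=\det g^{-1}$. Two $G$-invariant nowhere vanishing algebraic volume forms on this variety differ by a unit of a polynomial ring, that is, by a constant. Hence
\begin{equation}\label{eq:jacobian}
dg\,dP=c_v\,|\Delta(Y,\xi)|^{-1}\,dY\,d\xi\qquad\text{with }c_v>0\ .
\end{equation}

\begin{lemma}\label{lem:orbital}
Let $f$ and $\varphi$ be factorizable, with $f$ elliptic and compactly supported, and let $K=F[x]/(P)$.
\begin{enumerate}
\item If $f_v$ and $\varphi_v$ are standard, then $O_{P,v}=0$ unless $P\in\Ocal_v[x]$. In that case $O_{P,v}=\sum_J[R_v:J]^{-s}$, where $J$ runs over the ideals of finite index in $R_v\coloneqq\Ocal_v[x]/(P)$.
\item We have $O_P(f,\varphi,s)=e_P(s)\,\zeta_K(s)$, with $e_P$ holomorphic for $\re s>0$. If all $f_v,\varphi_v$ are non-negative, then $e_P(s)\geq0$ for real $s>0$.
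\end{enumerate}
\end{lemma}

\begin{proof}
(1) The integral counts the $C_P$-stable lattices $\Lambda\ni e_1$ with weight $[\Lambda:\Ocal_v^r]^{-s}$. These exist only if $P$ is integral, and they are then the fractional ideals containing $R_v$. Since $\Hom_{\Ocal_v}(R_v,\Ocal_v)\simeq R_v$, duality matches them with the ideals of the same index.

(2) By \eqref{eq:jacobian},
\begin{equation}\label{eq:leray}
O_{P,v}=c_v\iint f_v(Y)\,\varphi_v(\xi)\,|\Delta(Y,\xi)|^{s-1}\,d\xi\,d_PY\ ,
\end{equation}
where $d_PY=dY/dP$ is the Gelfand--Leray measure on the closed orbit with characteristic polynomial $P$. Up to a linear change of variables, which stays bounded on the support of $f_v$, the form $\Delta(Y,-)$ is the norm form of $K\otimes F_v$. So \eqref{eq:leray} converges absolutely for $\re s>0$. By (1), it is the Euler factor of $\zeta_K$ above $v$ for almost all $v$. These Euler factors have no zeros or poles for $\re s>0$, and they are positive for $s>0$.
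\end{proof}

\subsection{The nilpotent side}

Let $\eta$ be a Schwartz--Bruhat function on $\End(V)(\A)$. We say that $\eta$ is \emph{cuspidal along} a subspace $0\neq V'\subsetneq V$ if
\[
\int_{\Hom(V/V',V')(\A)}\eta(Y+U)\,dU=0\qquad\text{for all }Y\ .
\]
If $f$ is elliptic, then $\hat f$ and all its $G(\A)$-conjugates are cuspidal along every $V'$. Indeed, by Fourier inversion the integral involves only the values of $f$ on matrices which preserve a non-trivial subspace at each place.

Consider a flag $0=V_0\subsetneq\dots\subsetneq V_\ell=V$, and let $\nfrak$ be the nilradical of its stabilizer in $\gfrak$. Let $\Phi\in\bigoplus\End(\gr_jV)$ be nilpotent, and let $\theta\in\bigoplus\Hom(\gr_jV,\gr_{j+1}V)$. Put
\[
\eta(V_\bullet,\Phi,\theta)\coloneqq\int_{\nfrak(\A)}\eta(\Phi+U)\,\psi(\tr\theta U)\,dU\ .
\]
Here we have split the flag over $F$; the integral does not depend on the splitting. The next lemma is the counterpart of Proposition~\ref{prop:recursion}.

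\begin{lemma}\label{lem:poisson}
Let $0\neq B\subseteq V$, and let $\eta$ be cuspidal along every proper subspace containing $B$. Then
\[
\sum_{Y\in\End(V)\ \mathrm{nilpotent}}\eta(Y)=\sum\eta(V_\bullet,\Phi,\theta)\ ,
\]
provided that the right-hand side converges absolutely. The latter sum runs over the triples for which $B$ lies in $V_1$ and generates $\gr V$ under $\Phi$ and $\theta$.
\end{lemma}

\begin{proof}
We use induction on $\dim V$. Group the $Y$ according to the subspace $V_1$ generated by $B$ under $Y$, and to the restriction $\Phi_1=Y|_{V_1}$. The terms with $V_1=V$ are the triples with $\ell=1$.

Otherwise write $V=V_1\oplus V'$. The matrices $Y$ in the group are the sums $\Phi_1+U+Y'$, with $U\in\Hom(V',V_1)$ and $Y'\in\End(V')$ nilpotent. By Poisson summation in $U$, their contribution is
\[
\sum_{\theta_1\in\Hom(V_1,V')}\ \sum_{Y'}\eta_{\theta_1}(Y')\ ,\qquad\eta_{\theta_1}(Y')\coloneqq\int_{\Hom(V',V_1)(\A)}\eta(\Phi_1+U+Y')\,\psi(\tr\theta_1U)\,dU\ .
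\]
We have $\eta_0=0$, since $\eta$ is cuspidal along $V_1$.

Let $\theta_1\neq0$, and let $B'\subsetneq V'$ contain its image. Put $V''=V_1\oplus B'$. The space $\Hom(V',V_1)\oplus\Hom(V'/B',B')$ contains $\Hom(V/V'',V'')$, and the character $\psi(\tr\theta_1U)$ is trivial on this subspace. As $\eta$ is cuspidal along $V''$, the function $\eta_{\theta_1}$ is cuspidal along $B'$. So the induction hypothesis applies to $\eta_{\theta_1}$ and the image of $\theta_1$. It produces exactly the triples with the given $V_1$, $\Phi_1$ and $\theta_1$.
\end{proof}

Let $Q=MN$ be the standard parabolic subgroup attached to a decomposition $V=A_1\oplus\dots\oplus A_\ell$, so that $\nfrak=\bigoplus_{i<j}\Hom(A_j,A_i)$. The group $M$ acts on
\[
W\coloneqq\bigoplus_j\End(A_j)\oplus\bigoplus_j\Hom(A_j,A_{j+1})\oplus A_1\ .
\]
We call $w=(\Phi,\theta,\xi)\in W(F)$ \emph{stable} if $\Phi$ is nilpotent and $\xi$ generates $V$ under $\Phi$ and $\theta$. For $w\in W(\A)$ and $g\in G(\A)$, put
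\[
\Xi(w,g)\coloneqq\varphi(g^{-1}\xi)\int_{\nfrak(\A)}\eta\big(g^{-1}(\Phi+U)g\big)\,\psi(\tr\theta U)\,dU\ .
\]
For $U_0\in\nfrak(\A)$, we have $(1+U_0)^{-1}(\Phi+U)(1+U_0)\equiv\Phi+U+[\Phi,U_0]$ modulo $[\nfrak,\nfrak]$. Changes of variables in $U$ therefore give, for $m\in M(\A)$,
\begin{equation}\label{eq:equiv}
\Xi\big(w,(1+U_0)g\big)=\psi\big(\tr[\Phi,\theta]U_0\big)\,\Xi(w,g)\ ,\qquad\Xi(w,mg)=\delta_Q(m)\,\Xi(m^{-1}w,g)\ ,
\end{equation}
where $\delta_Q$ is the modulus character.

\begin{lemma}\label{lem:converge}
For real $\sigma>r+\dim W$,
\[
\int_{Q(F)\backslash G(\A)}\ \sum_{w\ \mathrm{stable}}|\Xi(w,g)|\,|\det g|^{-\sigma}\,dg<\infty\ .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:equiv} and the Iwasawa decomposition, it is enough to bound
\[
\int_{M(F)\backslash M(\A)}\ \sum_{w\ \mathrm{stable}}|\Xi(m^{-1}w,k)|\,|\det m|^{-\sigma}\,dm
\]
uniformly in $k\in\mathbf K$. The functions $\Xi(-,k)$ form a bounded family of Schwartz--Bruhat functions on $W(\A)$.

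If $w$ is stable, there are $r$ words in $\Phi,\theta$, of length less than $r$, which applied to $\xi$ give bases of all the $A_j$. There are finitely many choices of words, so we fix one. Taking these vectors as columns defines a polynomial map $\gamma\colon W\to\bigoplus\End(A_j)$, with $\gamma(bw)=b\,\gamma(w)$ for $b\in M$. Each $M(F)$-orbit on which $\gamma$ is invertible is free and contains exactly one point with $\gamma=1$. So it suffices to bound
\begin{equation}\label{eq:majorize}
\int_{M(\A)}\ \sum_{w\in W(F),\ \gamma(w)=1}|\Xi(bw,k)|\,|\det b|^\sigma\,db\ .
\end{equation}

For $\gamma(w)=1$ and $w'=bw$, both $b=\gamma(w')$ and $(\det b)\,w=\det\gamma(w')\cdot\gamma(w')^{-1}w'$ are polynomial functions of $w'$. Here $\det b$ multiplies as a scalar. Hence, for every $R$,
\[
|\Xi(bw,k)|\ll\mu_R(b)\,\mu_R\big((\det b)\,w\big)\ .
\]
In this bound $\mu_R(y)$ denotes $(1+\|y_\infty\|)^{-R}$ times the characteristic function of a suitable compact set in the finite adelic variables. Since the norm one idele classes form a compact group, we have $\sum_{w\in W(F)}\mu_R(cw)\ll1+|c|^{-\dim W}$ for all $c\in\A^\times$, if $R$ is large. Thus \eqref{eq:majorize} is at most a constant times
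\[
\int_{M(\A)}\mu_R(b)\,\big(|\det b|^\sigma+|\det b|^{\sigma-\dim W}\big)\,db\ .
\]
These are zeta integrals of matrix algebras of size at most $r$. They converge for $\sigma-\dim W>r$ and large $R$.
\end{proof}

For a partition $\lambda$ of $r$, identify $V$ with $V_\lambda$ by listing the monomials by increasing degree in $y$, starting with $e_1=1$. Let $Q_\lambda=M_\lambda N_\lambda$ be the parabolic subgroup attached to the grading, and let $\nfrak_\lambda$ be the Lie algebra of $N_\lambda$. Define
\begin{equation}\label{eq:Zlambda}
Z_\lambda(\eta,\varphi,s)\coloneqq\int_{N_\lambda(\A)\backslash G(\A)}\varphi(g^{-1}e_1)\Big(\int_{\nfrak_\lambda(\A)}\eta\big(g^{-1}(x_\lambda+U)g\big)\,\psi(\tr y_\lambda U)\,dU\Big)|\det g|^{-s}\,dg\ .
\end{equation}
The local integral $Z_{\lambda,v}$ is given by the same formula over $F_v$. The outer integrals converge absolutely for large $\re s$, by Lemma~\ref{lem:converge} and its proof. For factorizable data, $Z_\lambda=\prod_vZ_{\lambda,v}$. Let $\Theta^{\mathrm{nil}}_\eta$ be the part of the sum $\Theta_\eta$ over nilpotent matrices.

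\begin{proposition}\label{prop:unfold}
If $f$ is elliptic and $\eta=\hat f$, then for large $\re s$
\[
\int_{[G]}\Theta^{\mathrm{nil}}_\eta(g)\Eis(g,\varphi,s)\,dg=\sum_{|\lambda|=r}Z_\lambda(\eta,\varphi,s)\ .
\]
\end{proposition}

\begin{proof}
For each $\xi\neq0$, apply Lemma~\ref{lem:poisson} to the function $Y\mapsto\eta(g^{-1}Yg)$ and to $B=F\xi$. This gives
\[
\Theta^{\mathrm{nil}}_\eta(g)\sum_{\xi\neq0}\varphi(g^{-1}\xi)=\sum_Q\ \sum_{\delta\in Q(F)\backslash G(F)}\ \sum_{w\ \mathrm{stable}}\Xi(w,\delta g)\ ,
\]
where $Q$ runs over the standard parabolic subgroups. By Lemma~\ref{lem:converge}, the right-hand side converges absolutely for almost all $g$, as Lemma~\ref{lem:poisson} requires. It may also be integrated term by term against $|\det g|^{-s}$ over $G(F)\backslash G(\A)$.

Unfold the term of $Q$ to $Q(F)\backslash G(\A)$, and integrate first over $N(F)\backslash N(\A)$, which has volume one. By \eqref{eq:equiv}, only the $w$ with $[\Phi,\theta]=0$ survive. For such a $w$, the space $V$ is a cyclic $F[x,y]$-module, graded by the degree in $y$, on which $x$ is nilpotent. So $\lambda_j\coloneqq\dim A_j$ is a partition. The surviving $w$ form a single free $M(F)$-orbit, that of $w^\lambda\coloneqq(x_\lambda,y_\lambda,e_1)$. Unfolding this orbit gives \eqref{eq:Zlambda}.
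\end{proof}

\subsection{The local integrals}

Let $v$ be a finite place with residue field of cardinality $q_v$. For $\mu\in\Z_{\geq0}^r$ with sum $r$, define a function $\eta_\mu$, supported on $\gfrak(\Ocal_v)$, as follows: $\eta_\mu(Y)$ is the number of flags of type $\mu$ in $(\Ocal_v/\varpi)^r$ which are stable under $Y$. These are the test functions of a stacky point. The standard function is $\eta_{(r,0,\dots,0)}$.

\begin{proposition}\label{prop:local}
Let $\lambda$ be a partition of $r$ and $v$ a place of $F$.
\begin{enumerate}
\item $Z_{\lambda,v}(\eta,\varphi,s)$ continues meromorphically to $\C$.
\item For $t\in F_v^\times$,
\[
Z_{\lambda,v}(\widehat{f_t},\varphi,s)=|t|^{r+\rho+s\,\nsf(\lambda)+(1-s)\,\nsf(\lambda')}\,Z_{\lambda,v}(\hat f,\varphi,s)\ .
\]
\item Up to a positive constant,
\[
Z_{(1^r),v}(\hat f,\varphi,s)=\iint f(Y)\,\varphi(\xi)\,|\Delta(Y,\xi)|^{s-1}\,dY\,d\xi\ .
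\]
\item There is a number $p_0(r)$ with the following property. If $v$ has residue characteristic greater than $p_0(r)$, if $\psi_v$ has conductor $\Ocal_v$, and if $\varphi$ is standard, then
\[
\sum_\mu Z_{\lambda,v}(\eta_\mu,\varphi,s)\,\ubf^\mu=\Ht_\lambda(\ubf;q_v^{1-s},q_v^s)\prod_{\square\in\lambda}\frac1{1-q_v^{a-hs}}\ .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Xi_0(w)$ be the integral of the local function $\Xi(w,k)$ over $k\in\mathbf K_v$. It is a Schwartz--Bruhat function on $W(F_v)$. By \eqref{eq:equiv},
\begin{equation}\label{eq:Mform}
Z_{\lambda,v}(\eta,\varphi,s)=\int_{M_\lambda(F_v)}\Xi_0(bw^\lambda)\,|\det b|^s\,db\ .
\end{equation}

(1) Define $\gamma$ as in Lemma~\ref{lem:converge}, using the monomials of $\lambda$ as words. Let $\mathcal Y\subseteq W$ be the Zariski closure of $M_\lambda w^\lambda$. Then $\gamma$ identifies $\{\det\gamma\neq0\}\subset\mathcal Y$ with $M_\lambda$. So \eqref{eq:Mform} is the integral over $\mathcal Y(F_v)$ of a Schwartz--Bruhat function against $|\det\gamma|^s$ and an algebraic volume form on $\{\det\gamma\neq0\}$. Such integrals are meromorphic, by resolution of singularities \cite{Ati,Igu}. Indeed, on a resolution of the projective closure of $\mathcal Y$, the measure is locally monomial, $\det\gamma$ vanishes on each boundary divisor at finite distance, and $\Xi_0$ vanishes to infinite order on the divisors at infinity.

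(2) We have $\widehat{f_t}(Y)=|t|^{r^2}\hat f(tY)$. So $\Xi_0(\Phi,\theta,\xi)$ is replaced by $|t|^{r^2-\dim\nfrak_\lambda}\,\Xi_0(t\Phi,t^{-1}\theta,\xi)$. Here $r^2-\dim\nfrak_\lambda=r+\rho+\nsf(\lambda')$. Let $d\in M_\lambda$ multiply $x^iy^j$ by $t^{i-j}$. Then $dw^\lambda=(tx_\lambda,t^{-1}y_\lambda,e_1)$ and $\det d=t^{\nsf(\lambda')-\nsf(\lambda)}$. Now replace $b$ by $bd^{-1}$ in \eqref{eq:Mform}.

(3) For $\lambda=(1^r)$, we have $x_\lambda=0$, and $y_\lambda$ has ones just below the diagonal. Let $\mathfrak b$ be the space of upper triangular matrices. By Fourier inversion, the inner integral in \eqref{eq:Zlambda} is the integral of $f(g^{-1}Yg)$ over $Y\in y_\lambda+\mathfrak b$. Every such $Y$ is conjugate to a companion matrix by a unique element of $N_\lambda$, namely the matrix with columns $e_1,Ye_1,\dots,Y^{r-1}e_1$. This identifies $y_\lambda+\mathfrak b$ with $N_\lambda\times\{P\}$. As an isomorphism of affine spaces, it has constant Jacobian. Hence $Z_{(1^r),v}$ is a positive multiple of $\int O_{P,v}\,dP$, and we apply \eqref{eq:jacobian}.

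(4) Put $z=q_v^{-s}$. The number $\eta_\mu(g^{-1}Yg)$ counts the $r$-lattices $\Lambda$ of type $\mu$ with $\Lambda_0=g\Ocal_v^r$ and $Y\in\End\Lambda$. So $Z_{\lambda,v}(\eta_\mu,\varphi,s)$ is the sum, over the $N_\lambda(F_v)$-orbits of $r$-lattices of type $\mu$ with $e_1\in\Lambda_0$, of
\[
\frac{z^{\ind\Lambda}}{\vol(N_\lambda\cap\Aut\Lambda)}\int_{\nfrak_\lambda(F_v)}1_{\End\Lambda}(x_\lambda+U)\,\psi(\tr y_\lambda U)\,dU\ .
\]
By the Iwasawa and Bruhat decompositions, each orbit contains exactly one graded $\Lambda$. For this $\Lambda$, the integral vanishes unless $x_\lambda\in\End\Lambda$ and $\tr(y_\lambda\End\Lambda)\subseteq\Ocal_v$. The second condition says that $y_\lambda\Lambda_i\subseteq\Lambda_{i+r-1}$ for all $i$. When both conditions hold, the integral equals $\vol(\nfrak_\lambda\cap\End\Lambda)=\vol(N_\lambda\cap\Aut\Lambda)$. Therefore
\[
\sum_\mu Z_{\lambda,v}(\eta_\mu,\varphi,s)\,\ubf^\mu=\Zcal_{\lambda,r}(F_v;\ubf,z)\ .
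\]

It remains to carry Theorem~\ref{thm:lattices} over to $F_v$. We use the transfer principle of Cluckers and Loeser \cite{CL,CHL}. It states that, in sufficiently large residue characteristic, the validity of an identity between integrals of constructible motivic functions, with parameters, depends only on the residue field. The coefficient of $z^m\ubf^\mu$ in $\Zcal_{\lambda,r}(L)$ is a finite sum, over the types of the graded pieces, of volumes of subsets of $M_\lambda(L)$ relative to a parahoric subgroup. These subsets are cut out by conditions on valuations of polynomials, with $m\in\Z$ as a parameter. The corresponding coefficient on the right-hand side of Theorem~\ref{thm:lattices} is a constructible function of $m$. So that theorem holds for $F_v$, for all $m$ at once, when the residue characteristic exceeds a bound depending only on $r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sum}}

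Let $S$ contain the infinite places, the places of residue characteristic at most $p_0(r)$, those at which $f_v$ or $\varphi_v$ is not standard, and those at which $\psi_v$ does not have conductor $\Ocal_v$. Put $\eta_t\coloneqq\widehat{f_t}$. By Proposition~\ref{prop:local},
\begin{equation}\label{eq:euler}
Z_\lambda(\eta_t,\varphi,s)=|t|^{r+\rho+s\,\nsf(\lambda)+(1-s)\,\nsf(\lambda')}\prod_{v\in S}Z_{\lambda,v}(\hat f_v,\varphi_v,s)\prod_{\square\in\lambda}\zeta_F^S(hs-a)\ ,
\end{equation}
and this function is meromorphic.

The finite part of $\eta_t$ does not depend on $t$. So if $Y\in\gfrak(F)$ and $\eta_t(g^{-1}Yg)\neq0$, the coefficients $\operatorname{char}(Y)\in F^r$ of the characteristic polynomial lie in a fixed lattice of $(F\otimes\mathbb R)^r$. Choose a smooth compactly supported function $\beta$ on $(F\otimes\mathbb R)^r$ which equals $1$ near $0$ and vanishes at all other points of this lattice. Write $f_t=f_t'+f_t''$, where
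\[
\widehat{f'_t}(Y)=\eta_t(Y)\,\beta\big(\operatorname{char}(Y_\infty)\big)\ .
\]
Both summands have the same finite part as $f$, so they are elliptic. By Poisson summation, $\Theta_{f'_t}=\Theta^{\mathrm{nil}}_{\eta_t}$. Proposition~\ref{prop:unfold} and analytic continuation give
\[
I(f'_t,\varphi,s)=\sum_\lambda Z_\lambda(\eta_t,\varphi,s)\ .
\]

The archimedean part of $\widehat{f''_t}$ is $|t|^{r^2}\hat f_\infty(tY)\,(1-\beta(\operatorname{char}Y))$. The last factor vanishes near $Y=0$ and has derivatives of polynomial growth. So every Schwartz seminorm of this function is $O(t^{-R})$ for all $R$. The function is zero for large $t$ if $\hat f_\infty$ has compact support. Since $I$ is tempered, $I(f''_t,\varphi,s)=O(t^{-R})$, locally uniformly for $s\neq0,1$. The theorem now follows from \eqref{eq:elliptic} and \eqref{eq:euler}.\qed

\section{Values in the critical strip}\label{sec:values}

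In this section we prove Theorem~\ref{thm:main}. The gamma factors of a Dedekind zeta function have no zeros or poles in the critical strip, and they are positive on $]0,1[$. By the functional equation, we may therefore assume that $\sigma=\re s_0\geq1/2$. Put $m\coloneqq\ord_{s_0}\zeta_F$.

\subsection{Choice of the test functions}

Add to the prescribed places three finite places, carrying unramified algebras $K_v$ of splitting types $(r)$, $(r-1,1)$ and $(2,1^{r-2})$. A transitive subgroup of $\Sfrak_r$ which contains an $(r-1)$-cycle and a transposition is $\Sfrak_r$. So any field of degree $r$ with these completions is an $\Sfrak_r$-extension. Enlarge this set of places to a set $S$ as in the proof of Theorem~\ref{thm:sum}, and choose $K_v$ arbitrarily at the new places. Outside $S$, let $f_v$ and $\varphi_v$ be standard.

For $v\in S$, write $K_v=F_v[x]/(P_v)$. Let $f_v,\varphi_v\geq0$ be non-zero test functions supported in small compact neighbourhoods of $C_{P_v}$ and $e_1$. By Krasner's lemma, we may assume that every $Y$ in the support of $f_v$ has separable characteristic polynomial and satisfies $F_v[Y]\simeq K_v$. Since $\Delta(C_{P_v},e_1)=1$, we may also assume that $\Delta\neq0$ and $\re\big(|\Delta|^{s_0-1}\big)>0$ on the support of $f_v\otimes\varphi_v$.

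The function $f$ is then elliptic. Every $P$ with $O_P(f_t,\varphi,s)\not\equiv0$ defines an $\Sfrak_r$-extension with the prescribed completions. By Proposition~\ref{prop:local}(3) and \eqref{eq:euler},
\begin{equation}\label{eq:top}
A(s)\coloneqq Z_{(1^r)}(\hat f,\varphi,s)=A_S(s)\,\zeta_F^S(s)\,\zeta_F^S(2s)\cdots\zeta_F^S(rs)\ .
\end{equation}
Here $A_S$ is entire, positive on the real axis, and non-zero at $s_0$. The function $\zeta_F$ has no zeros with $\re s\geq1$. Hence $\ord_{s_0}A=m$ if $s_0\neq1/2$, and $\ord_{s_0}A=m-1$ if $s_0=1/2$.

\subsection{The size of the first moment}

Write $I_t(s)\coloneqq I(f_t,\varphi,s)$.

\begin{proposition}\label{prop:lower}
There exist an integer $0\leq j\leq m$ and a constant $C>1$ such that, for all large $t_0$, some $t\in[t_0,Ct_0]$ satisfies
\[
|I_t^{(j)}(s_0)|\gg|t|^{r+\rho+\sigma\rho}\ .
\]
If $s_0$ is real and $m=0$, then $I_t(s_0)/\zeta_F(s_0)$ is positive and $\gg|t|^{r+\rho+\sigma\rho}$ for all large $t$.
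\end{proposition}

\begin{proof}
The number $\nsf(\lambda)+\nsf(\lambda')$ counts the pairs of cells which share a row or a column. So it is at most $\rho$, with equality only for $\lambda=(1^r)$ and $\lambda=(r)$. For every other $\lambda$,
\[
\sigma\,\nsf(\lambda)+(1-\sigma)\,\nsf(\lambda')\leq\sigma(\rho-1)\ .
\]
Each Laurent coefficient of \eqref{eq:euler} at $s_0$ is $|t|^{r+\rho+s_0\nsf(\lambda)+(1-s_0)\nsf(\lambda')}$ times a polynomial in $L\coloneqq\log|t|$. Put
\[
A'(s)\coloneqq Z_{(r)}(\hat f,\varphi,s)\ ,\qquad\Gamma(s,L)\coloneqq A(s)\,e^{\rho sL}+A'(s)\,e^{\rho(1-s)L}\ .
\]
By Theorem~\ref{thm:sum} and Cauchy's formula, each Laurent coefficient of $|t|^{-r-\rho}I_t$ at $s_0$ differs from that of $\Gamma$ by $o(|t|^{\sigma\rho})$.

\smallskip
\emph{The case $s_0\neq1/2$.} The coefficient of $(s-s_0)^m$ in $\Gamma$ is
\[
c\,e^{\rho s_0L}+p(L)\,e^{\rho(1-s_0)L}\ ,
\]
where $c\neq0$ is the leading coefficient of $A$ and $p$ is a polynomial. If $\sigma>1/2$, the first term dominates. If moreover $s_0$ is real and $m=0$, then $c$ has the sign of $\zeta_F(s_0)$, by \eqref{eq:top}.

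If $\sigma=1/2$ and $p$ is not constant, the second term dominates. If $\sigma=1/2$ and $p$ is constant, the expression is $|t|^{\rho/2}$ times a non-zero periodic function of $L$. In all these cases we may take $j=m$.

\smallskip
\emph{The case $s_0=1/2$.} Put $\epsilon=s-1/2$ and
\[
\Gamma_0\coloneqq e^{-\rho L/2}\,\Gamma=A\,e^{\rho\epsilon L}+A'\,e^{-\rho\epsilon L}\ .
\]
The Laurent coefficients of $\Gamma_0$ in $\epsilon$ are polynomials in $L$. Those of negative order tend to zero as $L\to\infty$, because $I_t$ is holomorphic. So they vanish identically. We also have
\[
(\partial_L+\rho\epsilon)\,\Gamma_0=2\rho\,\epsilon A\,e^{\rho\epsilon L}\ ,
\]
and the right-hand side has order exactly $m$ in $\epsilon$. Hence some coefficient of $\Gamma_0$, of order $j$ with $0\leq j\leq m$, is a non-zero polynomial. This proves the first claim.

If $m=0$, the same identity shows that the coefficient of $\epsilon^0$ is $2\rho\,(\operatorname{Res}_{1/2}A)\,L$ plus a constant. By \eqref{eq:top}, this residue has the sign of $\zeta_F(1/2)$. Since $I_t$ is real on $]0,1[$ by Lemma~\ref{lem:orbital}, the second claim follows.
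\end{proof}

\subsection{A uniform bound for the individual terms}

\begin{lemma}\label{lem:upper}
For all $j\geq0$ and $\varepsilon>0$, we have $|O_P^{(j)}(f_t,\varphi,s_0)|\ll|t|^{\rho+\varepsilon}$, uniformly in $P$ and $t\geq1$.
\end{lemma}

\begin{proof}
Let $0<\delta<1$. We first bound $O_P$ on the line $\re s=1+\delta$. For $c\in F_v^\times$, put $P_c(x)=c^{-r}P(cx)$. Then $c^{-1}C_P$ is conjugate to $C_{P_c}$ by $\operatorname{diag}(1,c^{-1},\dots,c^{1-r})$. Hence
\begin{equation}\label{eq:scale}
O_{P,v}\big(f_v(c^{-1}\,\cdot\,),\varphi_v,s\big)=|c|^{\rho s}\,O_{P_c,v}(f_v,\varphi_v,s)\ .
\end{equation}

Let $v$ be infinite. The characteristic polynomial is a submersion on the compact support of $f_v$. So \eqref{eq:leray} is bounded for $\re s=1+\delta$, uniformly in $P$. By \eqref{eq:scale}, the infinite places together contribute $O(|t|^{\rho(1+\delta)})$.

Let $v$ be finite, with standard data. We use Lustig's formula \cite{Lus}: in a regular local ring of dimension two with residue field of cardinality $\mathsf q$, the sum of $(\text{index})^{-s}$ over the ideals of finite index is $\prod_{i\geq1}(1-\mathsf q^{\,i-1-is})^{-1}$. At most $r$ maximal ideals of $\Ocal_v[x]$ contain $P$. By Lemma~\ref{lem:orbital}(1),
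\[
|O_{P,v}|\leq\prod_{i\geq1}\big(1-q_v^{-1-i\delta}\big)^{-r}\ .
\]
At a finite place in $S$, the test functions are dominated by multiples of dilates of the standard ones. By \eqref{eq:scale} and a central translation of $g$, the same bound holds there up to a constant. The product over all finite places is thus $\ll\prod_{i\geq1}\zeta_F(1+i\delta)^r<\infty$.

We have shown that $O_P(f_t,\varphi,s)\ll|t|^{\rho(1+\delta)}$ for $\re s=1+\delta$. The argument applies equally to $f^\top$ and $\hat\varphi$. By \eqref{eq:elliptic}, the same bound therefore holds for $\re s=-\delta$. Between these two lines, $s(s-1)(s+2)^{-2}O_P(f_t,\varphi,s)$ is holomorphic and bounded, by Lemma~\ref{lem:decay} and the properties of $\Eis$. We conclude by the Phragm\'en--Lindel\"of principle and Cauchy's formula.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Take $j$ and $t$ as in Proposition~\ref{prop:lower}. The series in \eqref{eq:elliptic} may be differentiated term by term. By Lemma~\ref{lem:upper}, there are
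\[
\gg|t|^{r+\sigma\rho-\varepsilon}
\]
polynomials $P$ with $O_P^{(j)}(f_t,\varphi,s_0)\neq0$. By Lemma~\ref{lem:orbital}(2), the corresponding fields $K=F[x]/(P)$ satisfy $\ord_{s_0}\zeta_K\leq j\leq m$.

If $s_0$ is real and $m=0$, the same count applies to the polynomials with $O_P(f_t,\varphi,s_0)/\zeta_F(s_0)>0$. For these, $\zeta_K(s_0)/\zeta_F(s_0)>0$, because $e_P(s_0)\geq0$.

It remains to pass from polynomials to fields. Since $f$ has compact support, there is a positive integer $d$, independent of $P$ and $t$, with the following property. If $\vartheta$ is a root of one of our polynomials, then $d\vartheta$ is an algebraic integer all of whose conjugates over $\Q$ are $O(t)$. This gives
\[
|\disc K|\ll|t|^{2\rho}\ .
\]
Two distinct integers of $K$ differ by at least $1$ in some complex embedding. So $K$ contains $O(t^{[K:\Q]})=O(|t|^r)$ integers with all conjugates $O(t)$, uniformly in $K$. Each field therefore arises from $O(|t|^r)$ of our polynomials.

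We have found $\gg|t|^{\sigma\rho-\varepsilon}$ fields with the required properties, all of discriminant $O(|t|^{2\rho})$. Given a large $D$, Proposition~\ref{prop:lower} lets us choose $t$ so that these discriminants are at most $D$ and $|t|^{2\rho}\gg D$. Since $\varepsilon$ is arbitrary, the theorem follows.\qed

\end{document}
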